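\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathbf U}
\newcommand{\fg}{f_{\rm g}}
\newcommand{\fb}{f_{\rm b}}
\newcommand{\fc}{f_{\rm c}}
\newcommand{\D}{\mathsf D}
\newcommand{\Ga}{\Gamma^\alpha}
\begin{document}
\title[Well-posedness and blow-up for Boltzmann]{Well-posedness and finite time blow-up for the 3D Boltzmann equation with cutoff hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Boltzmann equation in $\R^3$ with collision kernel $|v-v_*|^\gamma b(\cos\theta)$ and $\gamma<1$. It is locally well-posed for large data in polynomially weighted Sobolev spaces. For $\gamma$ close to $1$, after a $C^n$-small change of a given cutoff angular kernel, we construct smooth positive data in these spaces, with finite mass, energy and entropy, whose solutions blow up in finite time. The singularity is an implosion driven by heat from fast particles in the tail of the datum. The blow-up results in the literature require $\gamma>\sqrt3$.
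\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Boltzmann equation has global renormalized solutions for large data \cite{DL}, and global smooth solutions near vacuum and near equilibrium. A central question is whether a large smooth solution can break down in three dimensions when the kernel lies in the physical range $\gamma\le1$. We show that it can.

Our starting point is the work of X. Chen and Holmer \cite{CH}. Continuing the dispersive approach of \cite{CDP}, they located the Sobolev regularity at which the solution map for the constant kernel stops being uniformly continuous. See \cite{CGSZ} for hard spheres and \cite{CSZ} for small critical data. The bad solution of \cite{CH} consists of a slow, concentrated bump and a bush of thin tubes of fast particles passing through it. The bush is cheap in Sobolev norm, yet it depletes the bump through the loss term. We keep this geometry and let the bush act through the gain term, as a heat source whose shape we choose.

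For large data, renormalized hard-sphere solutions with rough data are non-unique according to \cite{OAI}, while hard spheres in one space dimension are globally well-posed \cite{Zhu}. Singularities from smooth data were constructed for the Landau equation in \cite{BCGJVY}, and for the cutoff Boltzmann equation in \cite{JSWZZ}, which is the closest earlier result. Both papers lift the Euler implosions of \cite{SWWZ} and need $\gamma>\sqrt3$. Golding, Henderson and Silvestre \cite{GHS} showed that no known smooth Euler implosion can be lifted when $\gamma<\sqrt3$. A different fluid mechanism is therefore needed.

With $\T=\partial_t+v\cdot\nabla_x$, $z=v-v_*$ and $\hat z=z/|z|$, we consider
\begin{equation}\label{B}
\T f=Q(f,f)=\int_{\R^3}\int_{\mathbb S^2}|z|^\gamma b(|\hat z\cdot\omega|)\,[f(v')f(v_*')-f(v)f(v_*)]\,d\omega\,dv_*\quad\text{in }\R^{1+6}.
\end{equation}
Here $v'=v-(z\cdot\omega)\omega$, $v_*'=v_*+(z\cdot\omega)\omega$, and $d\omega$ has mass one. We assume Grad's cutoff condition $0\le b(a)\le Ca$, and use the norms
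\[
\|f\|_{\mathcal H^{s,k}}=\sum_{|\alpha|\le s}\|(1+|x|^2+|v|^2)^{k/2}\partial_x^\alpha f\|_{L^2_{x,v}} .
\]

\begin{definition}
An angular kernel $b_0\ge0$ is \emph{admissible} if it is bounded, supported in a compact subset of $(0,1)$, and bounded below by a positive constant on $[\frac14,\frac{31}{32}]$.
\end{definition}

For example, the angular kernels of hard spheres and of inverse power laws become admissible once the nearly grazing and nearly head-on collisions are cut off.

\begin{theorem}[Main Theorem -- Well-posedness/blow-up]\label{T:main}
Let $s\ge2$ be an integer and let $3\le k<4$.

\noindent(1) For $0\le\gamma<1$, equation \eqref{B} is locally well-posed in $\mathcal H^{s,k}$. Solutions are unique in $L^\infty_t\mathcal H^{s,k}$, and nonnegative data give nonnegative solutions.

\noindent(2) There is $\gamma_0=\gamma_0(s,k)<1$ with the following property. Let $\gamma_0<\gamma<1$, let $b_0$ be admissible, and let $n\ge2$. Then there is $b_1\ge0$, arbitrarily small in $C^{n-1}[0,1]$, such that for $b=b_0+b_1$ there is a datum $f_0$ satisfying:
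\begin{enumerate}
\item[2a)] $f_0\in C^\infty\cap\mathcal H^{s,k}$, $0<f_0\le C(1+|x|+|v|)^{-k-2}$, and
\[
\iint(1+|x|^2+|v|^2+|\log f_0|)f_0\,dx\,dv<\infty .
\]
\item[2b)] The solution exists on a finite interval $[0,T)$, conserves mass and energy, and for some $C_*>0$,
\[
\int f(t,0,v)\,dv=(C_*+o(1))(T-t)^{-6/7}\quad\text{as }t\nearrow T .
\]
In particular, $\|f(t)\|_{\mathcal H^{s,k}}\to\infty$.
\end{enumerate}
\end{theorem}

The main content is part (2). In similarity variables the solution converges to a local Maxwellian, see \eqref{limit}. Its parameters are given by the next theorem, in which $r=|y|$.

\begin{theorem}[heated implosion]\label{T:euler}
There are smooth radial functions $R,\Theta>0$ and $q\ge0$, and a smooth radial vector field $U$, such that with $\tau=-t$, $L=\tau^{5/7}$ and $y=x/L$,
\[
(\bar\rho,\bar u,\bar T)=\big(L^{-6/5}R,\ L^{-2/5}U,\ L^{-4/5}\Theta\big)(y),\qquad \bar q=\tau^{-1}L^{-4/5}q(y)
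\]
solve the monatomic Euler equations with temperature equation $D_tT+\frac23T\operatorname{div}u=\bar q$. Moreover:
\begin{enumerate}
\item[(a)] $R,U,\Theta,q$ are symbols of orders $-\frac65,-\frac25,-\frac45,-2$, and $R\sim\jp y^{-6/5}$, $\Theta\sim\jp y^{-4/5}$.
\item[(b)] With $W=U+\frac57y$ and $\mathsf c=\sqrt{5\Theta/3}$, we have $\inf\mathsf c\,\partial_r(|W|/\mathsf c)>0$ and $\nabla W(0)=\frac37\,{\rm Id}$.
\item[(c)] $q(y)=\int_{\mathbb S^2}I(|y\wedge\omega|)\,d\omega$ for an even function $0\le I\in C_c^\infty(\R)$.
\end{enumerate}
\end{theorem}

Property (c) says that the heat source is a positive superposition of straight lines. This is what a bush of tubes can supply.

\begin{remark}
The theorem has real limitations. The data decay only polynomially, roughly like $|v|^{-6}$, and the angular kernel has to be perturbed. We do not compute $\gamma_0$. Hard spheres, the constant kernel and Schwartz data are not covered, and no stability of the singularity is claimed.
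\end{remark}

\subsection{Organization of the Paper}
Section \ref{S:bil} contains the collision estimates, and \S\ref{S:wp} proves part (1) of Theorem \ref{T:main}. Part (2) is proved in \S\ref{S:blow}. We give a heuristic in \S\ref{s:mot}, set up the ansatz in \S\ref{s:prec}, estimate its pieces in \S\S\ref{s:size}--\ref{s:gas}, and conclude in \S\ref{s:pert}. Appendix \ref{A:profile} proves Theorem \ref{T:euler}, and Appendix \ref{A:lin} treats the linearized Euler system.

Several tools come from earlier work. Splitting a solution into Gaussian and polynomial parts goes back to \cite{Caf,GMM}. The macro--micro decomposition is that of \cite{LYY}; its top order cancellation is also used in \cite{JSWZZ}. Repulsivity estimates and the topological choice of data follow \cite{MRRS,BCG,CCSV}. The weight \eqref{mor} is a form of the moment lemma of \cite{LP}. Power-law collision cascades \cite{Sig,ZLF} and compression by external heating \cite{Nuc} are classical in physics.

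\section{Bilinear estimates}\label{S:bil}

Multiplying $f$ by a constant, we normalize $\int_0^1b=1$. Let $\mu$ be the sum of $b(a)\,da$ and its image under $a\mapsto\sqrt{1-a^2}$. Then
\[
\int a^2\,d\mu=1,\qquad\int a^{-3/2}\,d\mu<\infty .
\]
Let $S_af(v)$ be $a^{-3}$ times the average of $f(|v|e/a)$ over the circle $\{e\in\mathbb S^2:e\cdot\hat v=a\}$. Thus $\|S_a\|_{L^2\to L^2}\le a^{-3/2}$. Put $\mathcal S=\int S_a\,d\mu$ and $\nu_f=|\cdot|^\gamma*f$. By the weak form of \eqref{B}, the symmetric bilinear collision operator is
\begin{equation}\label{Q}
\begin{gathered}
2Q(f,g)=\int\mathcal G_a(f,g)\,d\mu-\nu_gf-\nu_fg,\\
\mathcal G_a(f,g)(v')=\int g(u)\,S_a\big[|\cdot|^\gamma f(\cdot+u)\big](v'-u)\,du .
\end{gathered}
\end{equation}
In $\mathcal G_a(f,g)$, an $f$-particle $v$ and a $g$-particle $u$ produce a particle $v'$ with $|v'-u|=a|v-u|$. Also $\mathcal G_a(f,g)=\mathcal G_{\sqrt{1-a^2}}(g,f)$.

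Given $\varsigma\ge1$, write $\jp v_*=(\varsigma^2+|v|^2)^{1/2}$ and $|f|_k=\|\jp v_*^kf\|_{L^2_v}$.

\begin{lemma}\label{L:poly}
For $k\ge\frac94$, each term of \eqref{Q}, and hence $Q$, satisfies
\begin{align}
|Q(f,g)|_{k-\gamma/2}&\lesssim\varsigma^{-3/4}\big(|f|_{k+\gamma/2}|g|_{9/4}+|g|_{k+\gamma/2}|f|_{9/4}\big),\label{p1}\\
|Q(f,g)|_{k-\gamma/2}&\lesssim|f|_{k+\gamma/2}\|\jp vg\|_{L^1}+|g|_{k+\gamma/2}\|\jp vf\|_{L^1}.\label{p2}
\end{align}
\end{lemma}

\begin{proof}
In the gain term we may assume $|u|\le|v|$, by symmetry. Then $\jp{v'}_*^{k-\gamma/2}|v-u|^\gamma\lesssim\jp v_*^{k+\gamma/2}$, and Minkowski's inequality gives the bound $\int a^{-3/2}d\mu\,|f|_{k+\gamma/2}\|g\|_{L^1}$. The part $|u|\le|v|$ of $\nu_gf$ has the same bound, and $\|g\|_{L^1}\lesssim\varsigma^{-3/4}|g|_{9/4}$.

For the part $|u|\ge|v|$ of $\nu_gf$, \eqref{p2} is immediate. For \eqref{p1}, put $k'=\min(k-\frac\gamma2,\frac94)>\frac32$, use $\jp v_*^{k-\gamma/2}|v-u|^\gamma\lesssim\jp v_*^{k'}\jp u_*^{k+\gamma/2-k'}$, and apply Cauchy--Schwarz in $u$.
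\end{proof}

In the next two lemmas, $\gamma>0$ and $M$ is a Maxwellian whose parameters $(\rho,u,T)$ range over a compact set with $\rho,T>0$.

\begin{lemma}\label{L:diss}
Let $k-\frac\gamma2>\frac72$ and $1\le\varsigma\le3$. There are $c_0,\Lambda,K_0>0$ such that
\[
\int2Q(M,f)f\jp v_*^{2k}\,dv\le-c_0|f|^2_{k+\gamma/2}+\Lambda\int_{|v|\le K_0}f^2\jp v_*^{2k}\,dv .
\]
\end{lemma}

\begin{proof}
With $k'=k-\frac\gamma2$, we have $\jp{v'}_*^{k'}|v-u|^\gamma\le a^{k'}|v|^{k'+\gamma}+C\jp u^{k'+1}\jp v^{k'}$. Hence the gain term has $|\cdot|_{k'}$ norm at most $\rho\theta|f|_{k+\gamma/2}+C|f|_{k'}$, where $\theta=\int a^{k'-3/2}d\mu<1$. Furthermore $\nu_M\ge\rho\jp v_*^\gamma-C$ and $|\nu_fM|_{k'}\lesssim|f|_{k'}$. The left side is therefore at most $-\frac12\rho(1-\theta)|f|_{k+\gamma/2}^2+C|f|_k^2$. The last term is absorbed for large $|v|$.
\end{proof}

\begin{lemma}\label{L:gauss}
With norms and pairing in $L^2(M^{-1}dv)$,
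\begin{gather*}
|(Q(f,g),h)|\lesssim\|f\|\|g\|\|\jp vh\|,\\
|(Q(f,g),h)|\lesssim\|\jp v^{\gamma/2}f\|\|\jp v^{\gamma/2}g\|\|\jp v^{\gamma/2}h\| .
\end{gather*}
If $b\ge b_0$ with $b_0$ admissible and $\int(1,v,|v|^2)G\,dv=0$, then $(Q(M,G),G)\le-c_0\|\jp v^{\gamma/2}G\|^2$.
\end{lemma}

\begin{proof}
The loss terms are handled by $|\nu_f|\lesssim\jp v^\gamma\|f\|$. For the gain term, Cauchy--Schwarz and $MM_*=M'M_*'$ give, for $\theta=0$ or $\gamma$, the bound
\[
\Big(\int|z|^\theta b\,\frac{f^2g_*^2}{MM_*}\Big)^{1/2}\Big(\int|z|^{2\gamma-\theta}b\,\frac{h'^2M_*'}{M'}\Big)^{1/2}.
\]
The last assertion is the coercivity estimate of \cite[Theorem 1.1]{Mou}. Its angular hypothesis, in the $\sigma$-representation, is $\inf_{\sigma_1,\sigma_2}\int\min_i b(\sigma_i\cdot\sigma_3)\,d\sigma_3>0$. It holds because the kernel is bounded below on $\frac78$ of the sphere.
\end{proof}

\section{Well-posedness}\label{S:wp}

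For $\epsilon_1>0$, the bounded weight
\begin{equation}\label{mor}
\mathsf m=1+\epsilon_1\int_0^\infty\jp{x+r\hat v}^{-6/5}dr\qquad\text{satisfies}\qquad\T\mathsf m=-\epsilon_1|v|\jp x^{-6/5}.
\end{equation}
Inserting it in an $L^2$ estimate for $\T$ produces the damping $|v|\jp x^{-6/5}$. Take $\varsigma=\jp x$. Then $|\T\log\jp v_*|\lesssim1$, and since $\gamma<1$,
\begin{equation}\label{sub}
\jp x^{-6/5}\jp v_*^\gamma\le\epsilon|v|\jp x^{-6/5}+C_\epsilon\qquad\text{for every }\epsilon>0 .
\end{equation}
By \eqref{p1} and $k\ge3$,
\[
|Q(f,g)|_{k-\gamma/2}\lesssim\jp x^{-6/5}\big(|f|_{k+\gamma/2}|g|_k+|g|_{k+\gamma/2}|f|_k\big).
\]
Consider the norm $\|f\|_{L^\infty_t\mathcal H^{s,k}}+\||v|^{1/2}\jp x^{-3/5}f\|_{L^2_t\mathcal H^{s,k}}$. Since $H^s_x$ is an algebra, the Duhamel term is bilinear in this norm, with constant $\lesssim\epsilon+C_\epsilon T$. Contraction gives existence and Lipschitz dependence.

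For uniqueness, estimate a difference $g$ in $|\cdot|_{k-\gamma/2}$. If $f\in\mathcal H^{s,k}$, then \eqref{p1} gives $|Q(f,g)|_{k-\gamma}\lesssim\jp x^{-6/5}|g|_k$. Now \eqref{sub} and Gronwall's inequality apply. The negative part satisfies $\T f_-\le\int\mathcal G_a(f_-,f_+)\,d\mu+|\nu_f|f_-$, so the same estimate preserves nonnegativity. This proves Theorem \ref{T:main}(1).

\begin{remark}\label{R:pers}
Suppose that a solution satisfies, for $|\alpha|\le s$,
\[
\jp v^k\partial_x^\alpha f\in L^\infty_tL^2,\quad\jp x^{-3/5}\jp v^{k+\gamma/2}\partial_x^\alpha f\in L^2_{t,x,v},\quad\|\jp v\partial_x^\alpha f\|_{L^1_v}\lesssim\jp x^{-6/5}.
\]
If its datum lies in $\mathcal H^{s,k}$, then it is the solution above. Indeed, for $\varsigma=\min(\jp x,i)$, \eqref{p2} and \eqref{sub} give a linear energy estimate that is uniform as $i\to\infty$.
\end{remark}

\section{Blow-up}\label{S:blow}

We put $\delta=1-\gamma$, place the singularity at $t=0$, and work on $[t_0,0)$. As above, $\tau=-t$, $L=\tau^{5/7}$ and $y=x/L$. We write $\tau_0,L_0$ for the initial values.

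\subsection{Motivating calculations}\label{s:mot}
This subsection is not used in the proof. The gas of Theorem \ref{T:euler} has collision frequency $\tau^{-(6+2\gamma)/7}\gg\tau^{-1}$, so it behaves as a fluid. A particle of speed $|v|$ crossing its core makes about $L^{-1/5}|v|^{-\delta}$ collisions. The core is thus opaque below the speed $V_*=L^{-1/(5\delta)}$ and transparent above it.

Send in tubes of width $L$ and speed $V\gg V_*$. A grazing collision with parameter $a$ gives a gas particle the speed $aV$. If $aV\ll V_*$, that particle shares its energy on the spot. If $aV\gg V_*$, it escapes. We choose $b_1$ to be a lacunary sum of bumps, so that no collision gives $aV\approx V_*$. The heating is then local, and proportional to the density of the tubes. For small $\delta$, the speed $V$ exceeds a high power of $1/L$, which makes the tubes small in $\mathcal H^{s,k}$.

\subsection{Precise formulation}\label{s:prec}

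\subsubsection*{Parameters}
We choose, in this order:
\begin{itemize}
\item $N\ge s+10$, large in terms of the profile (Appendix \ref{A:lin});
\item $\delta\le\frac1{10}$, small in terms of $N$ and $k$, which defines $\gamma_0$;
\item $\eta=10^{-4}/n$ and $\lambda=\eta\delta/(100n)$;
\item $\lambda_1\ll\lambda\delta$, then $\beta\ll\delta\lambda_1$, and $p=8+2/\beta$;
\item a large $K$, a small $\varepsilon_1$, and finally a small $\tau_0$.
\end{itemize}
Implicit constants may depend on everything chosen before $K$. By $o(1)$ we mean a quantity that tends to zero with $\tau_0$, uniformly in time. The smooth radial cutoff $0\le\chi\le1$ equals $1$ on $B_1$ and is supported in $B_2$.

Fix $0\le\varphi\in C_c^\infty(1,2)$ with $\varphi\not\equiv0$, and set
\[
a_j=e^{-2^j},\qquad b_1(a)=\sum_{j\ge j_0}a^n\varphi(a/a_j).
\]
Then $\|b_1\|_{C^{n-1}}\to0$ as $j_0\to\infty$. Near $a=0$, the measure $\mu$ is a constant multiple of $b_1\,da$. Put $m_j=\int_{a_j}^{2a_j}a^2d\mu\sim a_j^{n+3}$.

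\subsubsection*{Scales}
Define
\begin{gather*}
\ell=L\jp y,\quad c=\ell^{-2/5},\quad\varrho=c^3,\quad\xi=v/c,\quad\varkappa=\tau^{-1}\jp y^{-1/5},\quad d=\tau^{-1}\jp y^{-1/10},\\
V_*=L^{-1/(5\delta)},\quad w=V_*L^\lambda,\quad V_1=V_*L^{-\lambda},\quad Y=L^{-\lambda_1}.
\end{gather*}
Let $\zeta=\jp x^{-10}$ and $\rho_0=\zeta\bar\rho$. Let $M_0$ be the Maxwellian with parameters $(\rho_0,\bar u,\bar T)$, and let $\U_0$ be its moments against $\phi=(1,v,|v|^2)$. For $\ell\le1$ we have $\varrho c^\gamma\ge\tau^{-1}L^{-4/25}\jp y^{-39/25}$. Treating $\jp y\le L^{-1/10}$ and $\jp y\ge L^{-1/10}$ separately, we get
\begin{equation}\label{rates}
c/\ell\le c/L\le\varkappa\lesssim L^{1/100}(\rho_0c^\gamma+d).
\end{equation}

\subsubsection*{The beam}
Take $0\le\vartheta\in C_c^\infty(0,2)$ with $\sum_j\vartheta(\cdot+j)=1$. Let
\[
\vartheta_j(t)=\chi(t/t_0)\,\vartheta\big(j-\log_2(\eta\log\tfrac1L)\big)
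\]
for $t<0$, and $\vartheta_j=0$ for $t\ge0$. On the support of $\vartheta_j$ we have $L^{4\eta}\le a_j\le L^\eta$. Take $0\le\varphi_1\in C_c^\infty(1,2)$ with $\int|v|^{2+\gamma}\varphi_1(|v|)\,dv=3$. With $V=w/a_j$, set
\begin{gather*}
f_j^\circ(t,x,v)=\vartheta_j\,\frac{\tau^{-1}L^{-4/5}}{m_jV^{5+\gamma}}\,\varphi_1\Big(\frac{|v|}V\Big)I\Big(\frac{|x\wedge\hat v|}L\Big),\\
f_{{\rm b},j}(t,x,v)=f_j^\circ(t_c,x,v),\qquad t_c=t-\frac{x\cdot v}{|v|^2}.
\end{gather*}
Then $\fb=\sum_jf_{{\rm b},j}\ge0$ is smooth, and $\T\fb=0$. The source of slow recoils is
\[
J^\circ=\sum_j\int_{a_j}^{2a_j}S_a(|v|^\gamma f_j^\circ)\,d\mu,\qquad J=\chi(y/Y)J^\circ .
\]
It is supported in $w\le|v|\le4w$. By Theorem \ref{T:euler}(c), the angular average of $J$ is $\chi(y/Y)\,\bar q\,w^{-5}$ times a fixed smooth function of $|v|/w$, and
\begin{equation}\label{heat}
\int|v|^2J\,dv=3\chi(y/Y)\,\bar q .
\end{equation}

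\subsubsection*{The system}
We look for a solution of the form
\[
f=\fg+\fb+h+F+\fc .
\]
Here $\fg$ is the gas, $h$ consists of the fast scattered particles, $F$ is an explicit cascade constructed in Lemma \ref{L:F}, and $\fc$ is a correction. All functions are invariant under $(x,v)\mapsto(Ox,Ov)$ for $O\in O(3)$.

Let $\U=\int\phi\fg\,dv$, with density $\rho$, and let $M=M(\U)$ be the Maxwellian with these moments. Set
\begin{gather*}
e=\U-\U_0,\quad G=\fg-M,\quad\tilde f_{\rm g}=\chi(Lv)\fg,\quad f_\sharp=\fb+h+F,\\
\Sigma=\varkappa\jp\xi^p,\qquad\mathcal A=\Lambda\chi(x)\chi(\xi/K_0)\varrho c^\gamma,\qquad\mathcal N(g)=2Q(g,F)+J\textstyle\int g\,dv .
\end{gather*}
The constants $\Lambda,K_0$ come from Lemma \ref{L:diss}, applied to $M_0$ in the variable $\xi$ for $|x|\le2$. We use that lemma with the two exponents $4+\frac\gamma2$ and $m=\frac12(7+\gamma+5\beta)$. We solve
\begin{align}
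\T h&=\chi(x)(1-\chi(v/V_1))\,2Q(\tilde f_{\rm g},\fb+h),\label{eh}\\
\T\fg&=Q(\fg,\fg)-\Sigma G+\chi(\xi/K)\mathcal N(\fg)+\mathcal A\fc,\label{eg}\\
\T\fc&=2Q(\fg,\fc)-\mathcal A\fc+Q(f_\sharp+\fc,f_\sharp+\fc)\label{ec}\\
&\qquad+\Sigma G+(1-\chi(\xi/K))\mathcal N(\fg)+F_{\rm err},\notag
\end{align}
where
\[
F_{\rm err}=2Q(\fg,\fb+h)-\T h-\rho J-\T F .
\]
The sum of these equations is \eqref{B}. At $t=t_0$ we prescribe $h=0$, $G=0$ and $\fc=-F$. Thus $f(t_0)=M+\fb>0$. The initial value of $e$ is chosen in \S\ref{s:pert}.

\subsubsection*{Norms}
Let $\Ga$ denote a product of $|\alpha|$ vector fields among $L\partial_{x_i}$ and $Z=x\cdot\nabla_x+v\cdot\nabla_v$. Sums over $\alpha$ run over all products with $|\alpha|\le N$. The field $Z$ commutes with $\T$, and
\[
ZQ(f,g)=Q(Zf,g)+Q(f,Zg)+(3+\gamma)Q(f,g).
\]
Commuting $L\partial_{x_i}$ with $\T$ produces the damping $\frac5{7\tau}$, which has a favorable sign. On moments we define $Z\int\phi f=\int\phi Zf$. Since $Z$ generates a scaling, $ZM(\U)=M'(\U)Z\U$.

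Let $\psi$ be a rotation invariant weight whose logarithm has bounded $\Gamma$-derivatives. Then
\begin{equation}\label{sob}
\sup_x\ell^3\sum_{|\alpha|\le N-2}\int\psi|\Ga f|^2dv\lesssim\sum_\alpha\iint\psi|\Ga f|^2dv\,dx ,
\end{equation}
and the same holds on $\{|x|\le2\}$. For $|x|\le L$ this is the usual Sobolev inequality. For $|x|\ge L$ it is the one-dimensional one, because the sum on the left is radial and $x\cdot\nabla_x$ acts on $v$-integrals as $Z+3$. If $\psi$ contains the factor $M^{-1}$, then \eqref{sob} holds with an extra $\jp\xi^8$ on the right. In products we always apply \eqref{sob} to the factor with fewer derivatives.

For the gas, write $e=(e_0,e_1,e_2)$ according to the degree in $v$, and put
\begin{gather*}
|e|=\rho_0^{-1}\big(|e_0|+c^{-1}|e_1|+c^{-2}|e_2|\big),\qquad\|G\|_M^2=\rho_0^{-1}\textstyle\int G^2M^{-1}dv,\\
[g]=\rho_0^{-1}c^{3/2}\|\jp\xi^{10}g\|_{L^2_v},\\
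\omega=\ell^{-3}(1+\ell^{-2\beta})(1+\jp y^{-1/10}),\qquad\nu_G=\rho_0c^\gamma\jp\xi^\gamma+d+\Sigma,\\
E_{\rm g}=\sum_\alpha\int\omega\big(|\Ga e|^2+\|\Ga G\|_M^2\big)dx,\\
D_{\rm g}=\sum_\alpha\int\omega\big(d|\Ga e|^2+\|\nu_G^{1/2}\Ga G\|_M^2\big)dx .
\end{gather*}

For the other pieces, take $\varsigma^2=1+c^2$ in $\jp v_*$, and put
\begin{gather*}
A=L^{6/5},\qquad\Psi=A\jp v_*^{2m}+\jp v_*^{9/2},\qquad\varpi=\big(1+L^{-1/100}\jp y^{-1/10}\big)^{-1},\\
\mathsf E(f)=\sum_\alpha\iint\Psi|\Ga f|^2,\qquad\mathsf n(f)^2=\sum_\alpha\int\varpi^{-1}|\Ga f|_{9/4}^2\,dx,\\
\D(f)=\sum_\alpha\iint\varrho\jp v_*^\gamma\Psi|\Ga f|^2,\qquad\D^*(f)=\sum_\alpha\iint\varrho^{-1}\jp v_*^{-\gamma}\Psi|\Ga f|^2 .
\end{gather*}
Let $\D_\flat$ be $\D$ with an additional factor $\varpi$ in the integrand. Thus $L^{1/100}\D\lesssim\D_\flat\le\D$.

The ratio of the first term of $\Psi$ to the second is at least $A\jp v_*^{5/2+\gamma}\ge L^{-4/25}\jp y^{-34/25}$. So the first term dominates for $\jp y\le L^{-1/10}$, and $\mathsf n^2\lesssim\mathsf E$. Where this ratio is bounded, $\varrho\jp v_*^\gamma\le\jp v_*^{3+\gamma}\lesssim A^{-39/34}\le\tau^{-0.99}$. Hence
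\begin{equation}\label{second}
\varrho\jp v_*^{\gamma+9/2}\le\epsilon\varrho\jp v_*^\gamma\Psi+C_\epsilon\tau^{-0.99}\Psi .
\end{equation}
The two families of norms are linked by the identity
\begin{equation}\label{link}
Ac^{7+5\beta}\varkappa=\ell^{-3-2\beta}.
\end{equation}
Since $\varsigma^{-3/2}\lesssim\varrho^2\ell^3$, estimates \eqref{p1} and \eqref{sob} give
\begin{equation}\label{QQ}
\D^*(Q(f,g))\lesssim\D_\flat(f)\,\mathsf n(g)^2+\D_\flat(g)\,\mathsf n(f)^2 .
\end{equation}
Also, \eqref{p1} gives $|Q(g,f)|_{k'-\gamma/2}\lesssim\varrho[g]\,|f|_{k'+\gamma/2}$ for $k'=m$ and $k'=\frac94$. Therefore, when $E_{\rm g}$ is small,
\begin{equation}\label{QG}
\D^*(Q(\fg-M_0,f))\lesssim E_{\rm g}\D(f),\qquad\D^*(Q(\fg,f))\lesssim\D(f).
\end{equation}
Both estimates remain true with the factor $\varpi$ inserted on each side.

In \S\S\ref{s:err}--\ref{s:gas}, we consider a solution on $[t_0,t_1]$, with $t_1<0$, for which
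\[
\mathbf E_{\rm g}=\sup E_{\rm g}+\int D_{\rm g}\,dt\qquad\text{and}\qquad\mathbf E_{\rm c}=\sup\mathsf E(\fc)+\int\D(\fc)\,dt
\]
satisfy $\mathbf E_{\rm g}+\mathbf E_{\rm c}\le\varepsilon_1$. We write $\iota$ for any quantity bounded by $C_K\varepsilon_1^{1/2}+o(1)$.

\subsection{Size of the beam and of the cascade}\label{s:size}

\begin{lemma}[bounds on $\fb$]\label{L:b}
We have $\sup\mathsf n(\fb)+\int\D_\flat(\fb)\,dt=o(1)$ and $\jp v^k\Ga\fb\in L^\infty_tL^2$. Moreover, $\fb(t_0)$ satisfies 2a), except for strict positivity. For $|x|\le2$,
\begin{equation}\label{beam}
A\varrho\,\big\||v|^\gamma\Ga f_{{\rm b},j}\big\|_{L^2_v}^2\lesssim\tau^{-1}a_j^{-2n-6}V^{-7}L^{-3}\jp y^{-16/5}.
\end{equation}
\end{lemma}

\begin{proof}
Cut $\fb$ smoothly into pieces on which $-t_c\sim\tau'$, with $\tau'$ dyadic. Let $L'$ and $V$ be the corresponding scales, so that $V\ge L'^{\,1-1/(5\delta)}$. A piece has amplitude $O(L'^{-11/5}a_j^{-n-3}V^{-5-\gamma})$. It lives on $|v|\sim V$ and $|x\wedge\hat v|\lesssim L'$, in a phase volume $O(V^4L'^2\tau')$. Since $Zt_c=0$, the field $Z$ costs $O(1)$, while $L\partial_{x_i}$ costs $O(L/L')$. Hence
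\begin{equation}\label{piece}
\big\||v|^{k'}\Ga(\text{piece})\big\|_{L^2}^2\lesssim L'^{-6-2N}V^{2k'-6-2\gamma}.
\end{equation}
For $k'\le k<4$ and small $\delta$, this is at most $L'^2$.

At $t=t_0$ we have $|x|\lesssim|v|$ on the support. This gives the $\mathcal H^{s,k}$ bound and the pointwise bound. The energy of a piece is $\lesssim L'^{6/5}a_j^{-n-3}V^\delta\le L'a_j^{-n-4}\le L'^{1/2}$, which is summable. The other integrals in 2a) are controlled by the energy and the pointwise bound.

If $\tau'\sim\tau$, the directions $\hat v$ present at $x$ fill a solid angle $O(\jp y^{-2})$. This gives \eqref{beam} for such a piece, at every $x$. Its contribution to $\D_\flat$ is
\[
\lesssim L^{1/100}\tau^{-1}a_j^{-2n-6}V^{5\beta}\le L^{1/200}\tau^{-1}.
\]
Every other piece lies in $|x|\gtrsim V\tau'\gg1$. By \eqref{piece}, it contributes $\lesssim(V\tau')^{-6/5}L'^{-6-2N}V^{1+5\beta}\le L'$ to $\D_\flat$. Finally, $\varpi\sim1$ for $|x|\ge1$ and $\varpi^{-1}\lesssim L^{-1/100}$ everywhere, so \eqref{piece} also bounds $\mathsf n(\fb)$.
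\end{proof}

\begin{lemma}[the cascade]\label{L:F}
There is a function $F$, independent of the unknowns and supported in $|y|\le2Y$, such that:
\begin{enumerate}
\item[(a)] $\mathcal N(M_0)=0$ for $|\xi|\ge2K_0$;
\item[(b)] $\|\jp\xi^4\Ga\mathcal N(g)\|_{L^2(d\xi)}\lesssim\varkappa\sum_{|\alpha'|\le|\alpha|}[\Gamma^{\alpha'}g]$;
\item[(c)] $\sup\mathsf E(F)+\int\big(\D_\flat(F)+\D^*(\T F)\big)dt=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. Targets at rest.} Let $H=\sum_{i\ge0}\mathcal S^iJ$. Then $(1-\mathcal S)H=J$, and $H$ is supported in $|v|\le4w$. Let $\mathcal V$ be any product of boundedly many of the fields
\[
\tau\partial_t,\quad L\nabla_x,\quad x\cdot\nabla_x,\quad v\cdot\nabla_v,\quad v\wedge\nabla_v .
\]
They all commute with $\mathcal S$. We split $\mathcal VJ$ into its angular average and the remainder.

On radial functions,
\[
\mathcal S\big(|v|^{-5}\psi(|v|)\big)=|v|^{-5}\int a^2\psi(|v|/a)\,d\mu .
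\]
For $\psi=(1-|v|/8w)_+$, the function $(1-\mathcal S)(|v|^{-5}\psi)$ is nonnegative, and it is $\gtrsim w^{-5}$ on the support of $J$. The operator $\mathcal S$ preserves positivity, and $|\mathcal V\bar q|\lesssim c^2\varkappa/\jp y$. Hence the radial part of $\mathcal VH$ is $O(\varkappa\varrho^{-1}|\xi|^{-5})$.

On functions with zero angular mean, the norm of $\mathcal S$ in $L^2(|v|^{7-2\theta}dv)$ is at most $\int a^{2-\theta}\sup_{l\ge1}|P_l(a)|\,d\mu$, where $P_l$ are the Legendre polynomials. This is less than $1$ for a small fixed $\theta\in(0,\frac12)$. So the nonradial part has $L^2(|\xi|^{7-2\theta}d\xi)$ norm $\lesssim Y^C(c/w)^\theta\varkappa/\varrho\lesssim\varkappa/\varrho$.

Together, with norms in $L^2(\{|\xi|\ge1\},d\xi)$,
\begin{equation}\label{H}
\big\||\xi|^3\mathcal VH\big\|\lesssim\varkappa/\varrho,\qquad\big\||\xi|^{(7+5\beta)/2}\mathcal VH\big\|\lesssim Y^C(w/c)^{5\beta/2}\varkappa/\varrho .
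\end{equation}

\emph{Step 2. Moving targets.} Let $F_1=(1-\chi(\xi))|v|^{-\gamma}H$, and define $\mathcal N_1$ as $\mathcal N$, with $F_1$ in place of $F$. By \eqref{Q},
\[
\mathcal N_1(g)=\int g(u)\,(\Phi_u+J)\,du-\nu_{F_1}g,\qquad\Phi_u(v)=(\mathcal S-1)\big[|\cdot|^\gamma F_1(\cdot+u)\big](v-u).
\]
The value of $\mathcal Sf$ at $v$ involves only larger speeds. Therefore $\Phi_0+J=0$ for $|\xi|\ge2$.

In the region $|v|\ge8(c+|u|)$, write $\Phi_u-\Phi_0$ as the integral of its $u$-derivative. That derivative is $|v|^{-1}$ times a combination of $v\cdot\nabla_v$ and $v\wedge\nabla_v$, so it gains one power of $\jp\xi$. In the complementary region, use the boundedness of $\mathcal S$ and $\jp\xi\lesssim\jp{u/c}$. In both regions the first bound of \eqref{H} gives
\[
\|\jp\xi^4(\Phi_u+J)\|_{L^2(d\xi)}\lesssim\jp{u/c}^6\varkappa/\varrho .
\]
Since $|\nu_{F_1}|\lesssim\varkappa\jp\xi$, this proves (b) for $\mathcal N_1$ when $\alpha=0$. Derivatives are treated in the same way, because the differentiated pair $(H,J)$ again satisfies $(1-\mathcal S)H=J$.

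\emph{Step 3. Removing the remaining tail.} Let $\mathcal B=2Q(M_0,\cdot)-\mathcal A$. By Lemma \ref{L:diss} with exponent $4+\frac\gamma2$ and the Lax--Milgram theorem, we can solve $\mathcal BF_2=-\mathcal N_1(M_0)$. Differentiating this equation and using induction,
\[
\|\jp\xi^{4+\gamma}(\tau\partial_t)^i\Ga F_2\|_{L^2(d\xi)}\lesssim\varkappa/(\varrho c^\gamma),\qquad i\le1,\quad|\alpha|\le N+2 .
\]
Put $F=F_1+F_2$. Then $\mathcal N(M_0)=\mathcal AF_2$, which is (a), and (b) follows from \eqref{p1}.

By \eqref{H} and \eqref{link}, $\D(F)\lesssim Y^Cw^{5\beta}\tau^{-1}$. Hence
\[
\D_\flat(F)\lesssim L^{1/100}Y^Cw^{5\beta}\tau^{-1},\qquad\mathsf E(F)\lesssim L^{4/25}Y^Cw^{5\beta}.
\]
The operator $\T$ costs $\tau^{-1}+|v|/L\lesssim Y^C\varrho\jp v_*^\gamma(\jp v_*/V_*)^\delta$. Now $F_1$ lives on $|v|\le4w$, and $F_2$ has more than $\delta$ spare powers of $\jp\xi$. So $\D^*(\T F)\lesssim L^{2\lambda\delta}Y^Cw^{5\beta}\tau^{-1}$. Since $w^{5\beta}\le L^{-\beta/\delta}$, our choice of $\lambda_1$ and $\beta$ gives (c).
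\end{proof}

\subsection{Bounding the scattered particles and the forcing term}\label{s:err}

\begin{lemma}[bounds on $h$ and $F_{\rm err}$]\label{L:err}
We have
\[
\sup\mathsf n(h)^2+\sup L^{1/100}\mathsf E(h)+\int\big(\D_\flat(h)+\D^*(F_{\rm err})\big)dt=o(1).
\]
\end{lemma}

\begin{proof}
Write
\[
\mathcal C(f)=\int\mathcal G_a(f,\tilde f_{\rm g})\,d\mu-\nu_{\tilde f_{\rm g}}f .
\]
Since $\tilde f_{\rm g}$ lives on $|v|\le2/L\ll V_1$, the source in \eqref{eh} is
\[
\mathcal P=\chi(x)(1-\chi(v/V_1))\,\mathcal C(\fb+h).
\]

\emph{Step 1. Integration along lines.} A free trajectory with $|v|\ge V_1$ crosses $\{|x|\le2\}$ in a time much shorter than $\tau$. So $L$ and $V_1$ are essentially constant during the crossing, and $|v|\ge V_1/2$ on the support of $h$ in this ball. Along the trajectory, $\int\varrho\,dt\lesssim L^{-1/5}/|v|$. Cauchy--Schwarz gives
\begin{equation}\label{line}
|v|^\gamma|\Ga h|^2\lesssim\Big(\frac{V_*}{|v|}\Big)^\delta\int\varrho^{-1}|\Ga\mathcal P|^2dt,\qquad\Big(\frac{V_*}{|v|}\Big)^\delta\lesssim L^{\lambda\delta}.
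\end{equation}
Over the whole future of the trajectory, $\int\varpi\varrho\,dt\lesssim L^{1/100}L^{-1/5}/|v|$, and $\Psi$ does not increase by more than a constant factor. Integrating \eqref{line} over all trajectories and using \eqref{QG},
\[
\int\D_\flat(h)\,dt\lesssim L_0^{2\lambda\delta}\int L^{1/100}\D^*(\mathcal P)\,dt\lesssim L_0^{2\lambda\delta}\int\big(\D_\flat(\fb)+\D_\flat(h)\big)dt .
\]
By Lemma \ref{L:b}, $\int\D_\flat(h)\,dt$ and $\int L^{1/100}\D^*(\mathcal P)\,dt$ are $o(1)$. Then \eqref{line} also bounds $L^{1/100}\mathsf E(h)$ and $\mathsf n(h)$.

\emph{Step 2. A weaker norm, in which $h$ is much smaller.} Let $\psi=(1+|v|/V_1)^{1-2n+\delta/4}$ and
\[
\mathsf W(f)=AV_1^{7+5\beta}\sum_\alpha\iint_{|x|\le2}\varrho\,\psi\,|v|^{2\gamma}|\Ga f|^2 .
\]
In $\mathcal G_a(f,\tilde f_{\rm g})$ we have $\psi(v')\lesssim a^{1-2n+\delta/4}\psi(v)$. Moreover $\int a^{-1-n+\delta/8}d\mu<\infty$. Hence, for $f$ supported in $|v|\ge V_1/2$,
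\begin{equation}\label{weak}
AV_1^{7+5\beta}\sum_\alpha\iint_{|x|\le2}\varrho^{-1}\psi\,|\Ga\mathcal C(f)|^2\lesssim\mathsf W(f).
\end{equation}
By \eqref{beam} and $a_jV=w$,
\[
\mathsf W(f_{{\rm b},j})\lesssim\tau^{-1}V_1^{5\beta}(V_1/w)^{2n+6}a_j^{-\delta/4}.
\]

We now use the gaps in $\mu$. Collisions of $f_{{\rm b},j}$ with $a\le2a_j$ produce speeds at most $5w<V_1$. All other collisions have $a\ge a_{j-1}=a_j^{1/2}$, and produce speeds $\gtrsim wa_j^{-1/2}\gg V_1$. On the latter, $(V_*/|v|)^{2\delta}\lesssim L^{-2\lambda}a_j^\delta$. So \eqref{line} and \eqref{weak} give
\[
\int\mathsf W(h)\,dt\lesssim\int V_1^{5\beta}L^{-(4n+14)\lambda+3\eta\delta/4}\,\frac{dt}\tau+L_0^{2\lambda\delta}\int\mathsf W(h)\,dt .
\]
The first integrand is at most $L^{\eta\delta/2}/\tau$. Therefore $\int\mathsf W(h)\,dt=o(1)$.

\emph{Step 3. The terms of $F_{\rm err}$.} We have
\begin{align*}
F_{\rm err}={}&(1-\chi(x))\,2Q(\fg,\fb+h)+\chi(x)\big\{2Q(\fg-\tilde f_{\rm g},\fb+h)-\nu_{\fb+h}\tilde f_{\rm g}\big\}\\
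&+\chi(x)\chi(v/V_1)\,\mathcal C(h)+\big\{\chi(x)\chi(v/V_1)\,\mathcal C(\fb)-\rho J\big\}-\T F .
\end{align*}
The first two terms have $\D^*\lesssim\D_\flat(\fb+h)$. For the first, use \eqref{QG} and $\varpi\sim1$. For the second, note that the Gaussian decay of $\fg$ makes $\fg-\tilde f_{\rm g}$ smaller than $\fg$ by a factor $L$, and that
\[
\|\jp v^\gamma f\|_{L^1}\lesssim V_1^{-2}|f|_{m+\gamma/2}\qquad\text{if $f$ lives on }|v|\ge V_1/2 .
\]
The third term has $\D^*\lesssim\mathsf W(h)$ by \eqref{weak}. The last one was bounded in Lemma \ref{L:F}.

It remains to treat the fourth term. As in Step 2,
\[
\chi(v/V_1)\,\mathcal C(f_{{\rm b},j})=\int_{a\le2a_j}\mathcal G_a(f_{{\rm b},j},\tilde f_{\rm g})\,d\mu ,
\]
which lives on $|v|\le5w$. By \eqref{beam}, the range $a\le2a_{j+1}=2a_j^2$ contributes $\lesssim\tau^{-1}w^{5\beta}a_j^{2n-1}$ to $\D^*$. In the range $a_j\le a\le2a_j$, we replace $\tilde f_{\rm g}$ by $\rho\delta_{v=0}$ and $t_c$ by $t$. This shifts velocities by at most $2/L$ and times by at most $2/V$, and changes the mass by a relative amount $O(L)$. On $|x|\le2$ the beam varies on scales no finer than $LV$ in $v$ and $\tau$ in $t_c$. By the mean value theorem, the error is $O(L+L^{-C}/w)$ relative to the main term, with $C$ absolute.

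What is left is $\rho\,(\chi(x)-\chi(y/Y))J^\circ$. By \eqref{beam} and $\int_{a_j}^{2a_j}a^{-3/2}d\mu\sim a_j^{n-1/2}$, its $\D^*$ norm is
\[
\lesssim\tau^{-1}w^{5\beta}\int_{|y|\ge Y}\jp y^{-16/5}dy\lesssim\tau^{-1}w^{5\beta}Y^{-1/5}.
\]
Each of these bounds is $\tau^{-1}$ times a positive power of $L$.
\end{proof}

\subsection{Estimate of the correction}

\begin{proposition}\label{P:c}
$\mathbf E_{\rm c}\lesssim(K^{-1/2}+\iota)\,\mathbf E_{\rm g}+o(1)$.
\end{proposition}

\begin{proof}
Apply $\Ga$ to \eqref{ec} and multiply by $\mathsf m\Psi\Ga\fc$, with $\epsilon_1$ small in \eqref{mor}. The factor $A$ decreases in time. Also
\[
|\T\log\jp v_*|\lesssim\ell^{-7/5}\le\epsilon\varrho\jp v_*^\gamma+C_\epsilon .
\]

Consider the principal term $\mathcal B\Ga\fc$. For $|x|\le1$, Lemma \ref{L:diss} yields the damping $\varrho\jp v_*^\gamma$ in the first part of $\Psi$. The second part is handled by \eqref{p1} and \eqref{second}. For $|x|\ge1$ the term is bounded by $C\varrho\jp v_*^\gamma\Psi|\Ga\fc|^2$ after integration in $v$, and this is absorbed by the damping from $\mathsf m$, as in \eqref{sub}. We thus obtain the dissipation $\D$, up to an error $C\tau^{-0.99}\mathsf E(\fc)$, which is integrable in time. Commutators with $\mathcal B$ involve fewer derivatives of $\fc$, and are handled by induction on $|\alpha|$.

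By \eqref{QQ}, \eqref{QG} and Lemmas \ref{L:b}--\ref{L:err}, the terms
\[
Q(\fg-M_0,\fc),\qquad Q(f_\sharp+\fc,f_\sharp+\fc),\qquad F_{\rm err}
\]
have $\int\D^*dt\le\iota\mathbf E_{\rm c}+o(1)$. The initial energy is $\mathsf E(F(t_0))=o(1)$.

For $K\ge2K_0$, Lemma \ref{L:F}(a) gives $(1-\chi(\xi/K))\mathcal N(\fg)=(1-\chi(\xi/K))\mathcal N(\fg-M_0)$. By Lemma \ref{L:F}(b) and \eqref{link}, this term has $\D^*\lesssim K^{-1+5\beta}D_{\rm g}$.

Finally, consider $\Sigma G$. By \eqref{link} and the decay of $\zeta$, the first part of $\Psi$ contributes $\lesssim\sum_\alpha\int\omega\varkappa\|\Ga G\|_M^2$ to $\D^*$. This is $\lesssim L^{1/100}D_{\rm g}$ by \eqref{rates}. The second part matters only for $\jp y\ge L^{-1/10}$, where $\varkappa\le\tau^{-0.99}$. There we use
\[
|\Ga(\Sigma G)|_{9/4}\,|\Ga\fc|_{9/4}\lesssim\ell^{-3}\varkappa\sum_{\alpha'}\|\Gamma^{\alpha'}G\|_M^2+\varkappa|\Ga\fc|^2_{9/4}.
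\]
Integrating in time completes the proof.
\end{proof}

\subsection{Estimate of the gas}\label{s:gas}

Let $\mathbf F_i(\U)=\int v_i\phi M\,dv$ and $\Pi_i=\int v_i\phi G\,dv$, and let $\mathbf e=(0,0,1)$ be the energy direction. By \eqref{eg} and Theorem \ref{T:euler},
\begin{gather}
\partial_te+\partial_i\big(\mathbf F_i(\U)-\mathbf F_i(\U_0)\big)+\partial_i\Pi_i=3\bar qe_0\mathbf e+\mathbf g,\label{mac}\\
\T G+M'\T e=2Q(M,G)+Q(G,G)-\Sigma G+\mathbf h,\label{mic}
\end{gather}
where $M'=M'(\U)$ and
\begin{align*}
\mathbf g={}&\int\phi\big\{\mathcal A\fc-\Sigma G-(1-\chi(\xi/K))\mathcal N(\fg-M_0)\big\}dv\\
&+\rho\Big(\int\phi J\,dv-3\bar q\mathbf e\Big)-\mathbf F_i(\U_0)\,\partial_i\log\zeta,\\
\mathbf h={}&\chi(\xi/K)\mathcal N(\fg)+\mathcal A\fc-M'\T\U_0 .
\end{align*}
By \eqref{link} and \eqref{sob},
\begin{equation}\label{Afc}
\sum_\alpha\int\omega\varkappa^{-1}\|\Ga\mathcal A\fc\|_M^2\,dx+\sup_x\varkappa^{-1}\|\mathcal A\fc\|_M^2\lesssim\D(\fc).
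\end{equation}
By \eqref{heat} and \eqref{rates}, the second line of $\mathbf g$ is $O(\varkappa/Y)$ in the norm $|\cdot|$. The moments of $(1-\chi(\xi/K))\mathcal N$ gain $K^{-1/2}$, by Lemma \ref{L:F}(b). Also $\int\omega d\,dx\lesssim L^{-2\beta}/\tau$. Hence
\begin{gather}
\sum_\alpha\iint\omega d^{-1}|\Ga\mathbf g|^2dx\,dt\lesssim\mathbf E_{\rm c}+(K^{-1}+o(1))\mathbf E_{\rm g}+o(1),\label{g}\\
\sum_\alpha\int\omega\varkappa^{-1}\|\Ga\mathbf h\|_M^2dx\le C_K\mathsf Z,\qquad\mathsf Z:=L^{-2\beta}\tau^{-1}+D_{\rm g}+\D(\fc).\label{hh}
\end{gather}

Let $\hat e(\sigma,y)$, with $\sigma=\log(\tau_0/\tau)$, be $e/\zeta$ expressed in the linear symmetrizing variables of Appendix \ref{A:lin}. Let $X$ be the space of radial $\hat e\in H^{N-1}(B_{Y_0})$. The radius $Y_0$ is a large constant, depending only on $N$ and the profile.

\begin{proposition}\label{P:g}
$\displaystyle\mathbf E_{\rm g}\lesssim E_{\rm g}(t_0)+\mathbf E_{\rm c}+\int L^{-2\beta}\|\hat e\|_X^2\,d\sigma+o(1)$.
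\end{proposition}

\begin{proof}
Let $\mathsf A=(\int\phi\otimes\phi\,M\,dv)^{-1}$. Then $M'\mathbf u=M\,\phi\cdot\mathsf A\mathbf u$, and $\mathsf A\mathbf F_i'$ is symmetric. Apply $\Ga$ to \eqref{mac} and \eqref{mic}. Multiply the results by $\omega\rho_0^{-1}\mathsf A\Ga e$ and $\omega\rho_0^{-1}M^{-1}\Ga G$, integrate, and add.

Suppose that $\int\omega\mathsf z^2dx\le C_K\mathsf Z$. By \eqref{rates},
\begin{equation}\label{harmless}
\int\omega\,\varkappa^{1/2}\mathsf z\,\|\Ga G\|_M\,dx\le C_KL^{1/200}\mathsf Z .
\end{equation}
We call such terms \emph{harmless}. Their time integral is $o(1)$.

\emph{Step 1. Terms with $|\alpha|+1$ derivatives.} Since $\Ga G$ has no moments, it is orthogonal to $M'\partial_t\Ga e$. The two remaining cross terms add up to
\[
\omega\rho_0^{-1}\big(\mathsf A\Ga e\cdot\partial_i\Ga\Pi_i+\mathsf A\partial_i\Ga e\cdot\Ga\Pi_i\big),
\]
where $\Ga\Pi_i=\int v_i\phi\,\Ga G\,dv$. This is harmless after an integration by parts.

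The commutator $[\Ga,M']\T e$ contains at most $|\alpha|$ derivatives of $e$. We eliminate $\partial_te$ by \eqref{mac}. Each $\partial_x$ comes with a factor of size $c$, and $c/L\le\varkappa$. So this commutator is harmless, by \eqref{Afc}. The term $\mathbf h$ is harmless by \eqref{hh}.

\emph{Step 2. The weights.} We have $\partial_t\log\omega\le-c_0d+C\varkappa$. By \eqref{mac} and \eqref{Afc},
\[
|\T\log M|\lesssim\varkappa\jp\xi^3+\|\mathcal A\fc\|_M\jp\xi^2\lesssim\varkappa\jp\xi^4+\D(\fc).
\]
Now $C\varkappa\jp\xi^4\le\frac12\Sigma+C'\varkappa$, and $C'\varkappa\|\Ga G\|_M^2$ is harmless. The term $\D(\fc)E_{\rm g}$ integrates to $\iota\mathbf E_{\rm g}$. The derivative of $\mathsf A$ is bounded in the same way. Thus $d$ and $\Sigma$ appear as dissipation.

\emph{Step 3. Collisions.} Rescaled to the variable $\xi$, Lemma \ref{L:gauss} supplies the dissipation $\rho_0c^\gamma\jp\xi^\gamma$. The commutators with $\Sigma$, and those with $Q(M,\cdot)$ in which the derivatives of $M$ are bounded pointwise, involve fewer derivatives of $G$. They are controlled by the lower order dissipation.

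In each remaining term, one factor carries up to $N$ derivatives of $e$ or $G$, and the other carries at most $N-2$ derivatives of $G$. Put $\upsilon=\min(1,\ell^\beta)$. The first bound of Lemma \ref{L:gauss}, together with \eqref{sob}, estimates these terms by
\[
CE_{\rm g}^{1/2}\sum_{\alpha'}\int\omega\,\upsilon\rho_0c^\gamma\|\jp\xi^4\Gamma^{\alpha'}G\|_M^2\,dx\lesssim E_{\rm g}^{1/2}D_{\rm g}.
\]
Here we used $\upsilon\rho_0c^\gamma\jp\xi^8\lesssim\nu_G$. This is clear if $\upsilon\jp\xi^8\le1$. Otherwise, $\jp\xi^{p-8}\ge\min(1,\ell)^{-1/4}\gtrsim\rho_0c^\gamma/\varkappa$.

\emph{Step 4. The Euler terms.} The standard estimate for symmetric hyperbolic systems bounds them by
\[
C\sum_{|\alpha'|\le|\alpha|}\int\omega\varkappa|\Gamma^{\alpha'}e|^2dx+\iota D_{\rm g}.
\]
Since $\varkappa=d\jp y^{-1/10}$, the region $|y|\ge Y_0$ is absorbed when $Y_0$ is large. The source $\mathbf g$ is handled by \eqref{g}. Let $E_i,D_i$ be the parts of $E_{\rm g},D_{\rm g}$ with $|\alpha|\le i$. Induction on $i\le N$ gives
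\begin{equation}\label{crude}
\sup E_i+\int D_i\,dt\lesssim\int L^{-2\beta}\|\hat e\|^2_{H^i(B_{Y_0})}d\sigma+\mathsf R,
\end{equation}
where $\mathsf R=E_{\rm g}(t_0)+\mathbf E_{\rm c}+(K^{-1}+\iota)\mathbf E_{\rm g}+o(1)$.

\emph{Step 5. The top derivative in the core.} Repeat the estimate for the derivatives $\partial_y^\alpha$ with $|\alpha|=N$, making two changes. Use the weight $\omega\Theta(y)^N$, and replace $\Ga e$ by the moment vector whose symmetrizing variables are $\partial_y^\alpha\hat e$. The two vectors differ by terms of order less than $N$, and $\Theta^N/\tau\lesssim\varkappa$. So Steps 1--3 are unchanged.

The part of the Euler terms that is quadratic in $\hat e$ is now given by Lemma \ref{L:red}, up to a term $O(L)D_{\rm g}$ from $\nabla\zeta$. The cubic part is at most $\iota D_{\rm g}$. The logarithmic derivatives of $L^3\omega$ along the characteristics are bounded independently of $N$. For large $N$ we therefore obtain
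\[
\iint\omega\,\Theta^N\tau^{-1}|\nabla_y^N\hat e|^2dx\,dt\lesssim\int D_{N-1}\,dt+\mathsf R .
\]
Combine this with \eqref{crude} for $i=N-1$ and $i=N$, and absorb $(K^{-1}+\iota)\mathbf E_{\rm g}$.
\end{proof}

\subsection{Perturbation argument}\label{s:pert}

\emph{Step 1. Local solvability.} After substituting \eqref{eh} into $F_{\rm err}$, the system \eqref{eh}--\eqref{ec} is semilinear, with no derivatives of the unknowns on the right. On a short interval starting at $t_1<0$, measure $h$ and $\fc$ by $\mathsf E$. Measure $\fg-M_0$ as in $E_{\rm g}$, with $M^{-1}$ replaced by
\[
M(t_1)^{-1}\exp\big(\sqrt{t-t_1}\,\varkappa|\xi|^2\big).
\]
This is again the reciprocal of a Maxwellian, so Lemma \ref{L:gauss} applies. Its logarithmic derivative along $\T$ is at most $\frac12\Sigma+C(t-t_1)^{-3/4}$.

The damping $\Sigma$ and the weight $\mathsf m$ gain $\varkappa\jp\xi^p$ and $|v|\jp x^{-6/5}$ in the energy estimates. By \S\ref{S:bil} and \eqref{sob}, the other terms lose at most $\varkappa\jp\xi^{10}$ and $\jp v^\gamma\jp x^{-6/5}$. These are strictly smaller powers, so Picard iteration converges as in \S\ref{S:wp}. The lifespan depends only on the norms and on a lower bound for $\tau$.

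On this interval $|\partial_t\U|\le C\varkappa$, so the weight dominates $M(t)^{-1}$ for short times. The iteration also propagates one more derivative, which justifies the integrations by parts above. With a fixed Maxwellian weight of temperature $2\bar T$, it gives continuous dependence on the data. By Lemma \ref{L:err}, the solution continues as long as $\mathbf E_{\rm g}+\mathbf E_{\rm c}\le\varepsilon_1$.

\emph{Step 2. The a priori bound.} On $B_{Y_0}$, equation \eqref{mac} reads $\partial_\sigma\hat e=\mathcal L\hat e+\mathsf f$. The forcing $\mathsf f$ consists of $\mathbf g$, $\nabla\Pi$, quadratic terms, and a term $O(L)\hat e$. By \eqref{g}, \eqref{rates} and Proposition \ref{P:c},
\[
\mathsf F^2:=\int L^{-2\beta}\|\mathsf f\|_X^2\,d\sigma\lesssim(K^{-1/2}+\iota)\mathbf E_{\rm g}+o(1).
\]
Choose $\beta$ outside the finite exceptional set of Lemma \ref{L:spec}, and split $X=X_u\oplus X_s$ accordingly. Let $P_u$ be the projection onto $X_u$ and $\mathbf a=L^{-\beta}P_u\hat e$. Then
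\begin{equation}\label{ode}
\mathbf a'=\mathcal L_u\mathbf a+L^{-\beta}P_u\mathsf f,\qquad\|e^{-\sigma\mathcal L_u}\|\lesssim e^{-c_0\sigma}\quad(\sigma\ge0).
\end{equation}
By density, there is a finite-dimensional space of smooth, compactly supported, radial functions that $P_u$ maps isomorphically onto $X_u$. We take $\hat e(0)$ in this space. It is then determined by $\mathbf a_0=\mathbf a(0)$, and $E_{\rm g}(t_0)\lesssim|\mathbf a_0|^2$.

Let $|\mathbf a_0|\le\varepsilon$, and suppose that $\mathcal I(\sigma):=\int_0^\sigma|\mathbf a|^2\le3\varepsilon^2$. Duhamel's formula on $X_s$ and Young's inequality give $\int L^{-2\beta}\|\hat e\|_X^2d\sigma\lesssim\varepsilon^2+\mathsf F^2$. Propositions \ref{P:c} and \ref{P:g} then yield
\begin{equation}\label{boot}
\mathbf E_{\rm g}+\mathbf E_{\rm c}\le C\varepsilon^2,\qquad\mathsf F^2\le C(K^{-1/2}+\iota)\varepsilon^2+o(1).
\end{equation}
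Fix $K$ large, then $\varepsilon_1$ small, then $\varepsilon$ with $C\varepsilon^2\le\varepsilon_1/2$, and then $\tau_0$ small. This closes the bootstrap, and makes $\mathsf F/\varepsilon$ as small as we wish. So the solution exists and satisfies \eqref{boot} as long as $\mathcal I\le3\varepsilon^2$.

\emph{Step 3. Choice of the datum.} Let $\sigma_*(\mathbf a_0)$ be the time at which the strictly increasing function $\mathcal I(\sigma)+\varepsilon^2(1-e^{-\sigma})$ reaches $2\varepsilon^2$. Suppose that $\sigma_*<\infty$ for every $|\mathbf a_0|\le\varepsilon$. Then $\sigma_*$ is continuous. By \eqref{ode}, the map
\[
\mathbf a_0\mapsto e^{-\sigma_*\mathcal L_u}\mathbf a(\sigma_*)=\mathbf a_0+\int_0^{\sigma_*}e^{-\sigma\mathcal L_u}L^{-\beta}P_u\mathsf f\,d\sigma
\]
differs from the identity by at most $C\mathsf F\le\varepsilon/2$. By Brouwer's theorem, it has a zero. For that datum $\mathbf a(\sigma_*)=0$. Solving \eqref{ode} backward gives $\mathcal I(\sigma_*)\le C\mathsf F^2<\varepsilon^2$, which contradicts the definition of $\sigma_*$. Hence, for some $\mathbf a_0$, the solution exists on $[t_0,0)$ and satisfies \eqref{boot}. If $X_u=\{0\}$, this already follows from Step 2.

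\emph{Step 4. Proof of Theorem \ref{T:main}(2).} The datum $M(t_0)+\fb(t_0)$ satisfies 2a) by Lemma \ref{L:b}. On compact subintervals of $[t_0,0)$, every piece of $f$ has $\jp v^k\Ga(\cdot)\in L^\infty_tL^2$ and $\D(\cdot)\in L^1_t$. Here we use $k\le m$, which holds for small $\delta$. By \eqref{sob}, $\|\jp v\partial_x^\alpha f\|_{L^1_v}\lesssim\jp x^{-3/2}$ for $|\alpha|\le s$. Remark \ref{R:pers} now shows that $f$ is the unique, nonnegative $\mathcal H^{s,k}$ solution.

On such subintervals, the gain and loss terms are integrable against $1+|v|^2$. Indeed, their $v$-integrals are $\lesssim\|f\|_{L^1_v}|f|_{m+\gamma/2}$, and both $\jp x^{3/5}\|f\|_{L^1_v}$ and $\jp x^{-3/5}|f|_{m+\gamma/2}$ lie in $L^2_{t,x}$. So mass and energy are conserved.

For bounded $y$, \eqref{sob} gives
\[
[\fg-M_0]\lesssim L^\beta,\qquad\|f_\sharp+\fc\|_{L^1_v}\lesssim\varrho L^{1/200}\,\mathsf n(f_\sharp+\fc).
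\]
Therefore, as $t\nearrow0$,
\begin{equation}\label{limit}
f(t,Ly,L^{-2/5}v)\longrightarrow\frac{R(y)}{(2\pi\Theta(y))^{3/2}}\exp\Big(-\frac{|v-U(y)|^2}{2\Theta(y)}\Big)
\end{equation}
in $L^1_v$, locally uniformly in $y$. In particular, $\int f(t,0,v)\,dv=(R(0)+o(1))\tau^{-6/7}$. This quantity is bounded by $C\|f(t)\|_{\mathcal H^{s,k}}$, and the proof is complete. \qed

\appendix
\section{Construction of the heated implosion}\label{A:profile}

We identify radial vector fields with their radial components, and put $P=R\Theta$. The equations are
\begin{gather*}
\tfrac67R+WR'+R\operatorname{div}U=0,\qquad\tfrac27U+WU'+P'/R=0,\\
\tfrac{10}7P+WP'+\tfrac53P\operatorname{div}U=Rq .
\end{gather*}

\emph{The inner region.} Take $U=-\frac27r\jp r^{-3}$. Then $\operatorname{div}U=-\frac67\jp r^{-5}$ and $W=\frac r7(5-2\jp r^{-3})$, so $rW'/W\ge1$. With $R(0)=1$, the first equation gives
\[
-\frac{rR'}R=\frac{6(1-\jp r^{-5})}{5-2\jp r^{-3}}\in[0,k_*]\qquad\text{for some }k_*<2 .
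\]
The second gives $P=P_0+P_1$, where $P_1'$ is $O(r)$ at $0$ and $O(r^{-3})$ at infinity. We take the constant $P_0$ large. The third equation defines $q$:
\[
Rq=\tfrac{10}7P_0(1-\jp r^{-5})(1+P_0^{-1}\psi),
\]
with $\psi$ and $r\psi'$ bounded independently of $P_0$. Hence $q\ge0$ and $(r^2q)'\ge0$. Also $\mathsf X=W^2/\Theta=W^2R/P$ satisfies $r\mathsf X'/\mathsf X\ge c_0>0$.

Abel's inversion formula gives $q(r)=\int_0^{\pi/2}I(r\sin\theta)\sin\theta\,d\theta$, which is the identity in (c), with
\[
I(r)=\frac2\pi\int_0^{\pi/2}(2q+rq')(r\sin\theta)\sin^2\theta\,d\theta\ge0 .
\]

\emph{The outer region.} Cut $I$ off smoothly between $r_1$ and $r_1+1$, with $r_1$ large, and redefine $q$ by (c). The new $q$ is unchanged for $r\le r_1$, and it is no larger than before. For $r>r_1+1$,
\[
r^2q=\int I(r')\,r'\,(1-r'^2/r^2)^{-1/2}dr' .
\]
So $q$ is a symbol of order $-2$, and $rq'/q\le-2$ there.

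For $r\ge r_1$ we solve the equations with this $q$. Let
\[
\mathsf z=\frac{5r}{7W},\qquad\theta=\frac{rq}{W\Theta},\qquad\mathsf l=\frac{rW'}W ,
\]
and let a dot denote $r\partial_r$. The equations become
\[
\frac{\dot R}R=-\mathsf l-2+\tfrac95\mathsf z,\qquad\frac{\dot\Theta}\Theta=\theta+\frac23\frac{\dot R}R,\qquad\frac{\dot P}P=-\mathsf X\big(\mathsf l-\tfrac35\mathsf z-\tfrac25\mathsf z^2\big).
\]
For large $\mathsf X$, they determine $\mathsf l=\frac35\mathsf z+\frac25\mathsf z^2+O(1/\mathsf X)$ as a smooth function of $(\mathsf z,1/\mathsf X,\theta)$. With $\epsilon=|\mathsf z-1|+1/\mathsf X$, we get
\[
\dot{\mathsf z}=\mathsf z(1-\mathsf l),\qquad\frac{\dot{\mathsf X}}{\mathsf X}=\frac{14}5-\theta+O(\epsilon),\qquad\frac{\dot\theta}\theta=\frac{\dot q}q+\frac45-\theta+O(\epsilon).
\]
As $r_1\to\infty$, the data at $r_1$ tend to $(\mathsf z,1/\mathsf X,\theta)=(1,0,2)$. The interval $[r_1,r_1+1]$ has small logarithmic length, so $\epsilon$ stays small and $\theta\le2.1$ on it.

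Beyond that interval, a region in which $|\mathsf z-1|$ and $1/\mathsf X$ are small and $\theta\le2.1$ is invariant. In it, $\dot{\mathsf X}\ge\mathsf X/2$ and $\dot\theta\le-\theta$. So the solution is global, and $\epsilon+\theta$ decays like a power of $r$. Integrating the equations gives
\[
R\sim r^{-6/5},\qquad\Theta\sim r^{-4/5},\qquad\mathsf X\sim r^{14/5},\qquad\mathsf z-1=O(r^{-7/5}).
\]
Hence $U=W(1-\mathsf z)=O(r^{-2/5})$. Repeated differentiation of the equations gives the symbol bounds in (a). Finally,
\[
\mathsf c\,\partial_r\Big(\frac W{\mathsf c}\Big)=\frac W{2r}\,\frac{\dot{\mathsf X}}{\mathsf X}
\]
is bounded below on $(0,\infty)$, which proves (b). \qed

\section{The linearized Euler system}\label{A:lin}

Linearize the heated Euler equations at $(\bar\rho,\bar u,\bar T)$, keeping $\bar q$ fixed. Let $\hat e=(\pi,\mathbf w,S)$, where
\begin{itemize}
\item $\pi$ is $\frac35$ of the relative variation of the pressure;
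\item $\mathbf w$ is the variation of the velocity divided by $\sqrt{5\bar T/3}$;
\item $S$ is $\sqrt{27/50}$ times the variation of $\log(T\rho^{-2/3})$.
\end{itemize}
In these variables, $\rho_0^{-1}\mathsf A(\U_0)e\cdot e=\frac53|\hat e|^2$, and the system reads
\[
\partial_\sigma\hat e=\mathcal L\hat e:=-(W_i+\mathsf c\,\mathsf J_i)\partial_i\hat e-\mathsf B(y)\hat e,\qquad\mathsf J_i\partial_i\hat e=(\operatorname{div}\mathbf w,\nabla\pi,0).
\]
The matrices $\mathsf J_i$ are constant and symmetric. The matrix $\mathsf B$ is bounded together with its derivatives.

\begin{lemma}[repulsivity]\label{L:red}
There are $c_1,C_1>0$ such that, for every $j\ge1$ and every radial $\hat e$,
\begin{align*}
\Theta^j\,\nabla^j\hat e\cdot\nabla^j\mathcal L\hat e\le{}&-\tfrac12\partial_i\big(\Theta^j\,\nabla^j\hat e\cdot(W_i+\mathsf c\,\mathsf J_i)\nabla^j\hat e\big)\\
&-(c_1j-C_1)\Theta^j|\nabla^j\hat e|^2+C_j\Theta^j\sum_{j'<j}|\nabla^{j'}\hat e|^2 .
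\end{align*}
\end{lemma}

\begin{proof}
Put $\mathsf J_r=\hat y_i\mathsf J_i$. After removing the divergence and the factor $\Theta^j$, the top order terms proportional to $j$ are
\[
j\,\frac{\mathsf c'}{\mathsf c}\,\nabla^j\hat e\cdot(W+\mathsf c\,\mathsf J_r)\nabla^j\hat e-j\,\partial_l\nabla^{j-1}\hat e\cdot(\partial_lW_i+\partial_l\mathsf c\,\mathsf J_i)\,\partial_i\nabla^{j-1}\hat e .
\]
The other top order terms are $O(|\nabla^j\hat e|^2)$, uniformly in $j$.

On a small fixed ball, the displayed expression equals $-j(\frac37+O(r))|\nabla^j\hat e|^2$. Outside that ball, radial symmetry gives
\[
\partial_i\nabla^{j-1}\hat e=\hat y_i\partial_r\nabla^{j-1}\hat e+O_j(|\nabla^{j-1}\hat e|).
\]
The terms containing $\mathsf J_r$ then cancel. What remains is $-j\,\mathsf c\,\partial_r(W/\mathsf c)\,|\nabla^j\hat e|^2$, up to lower order terms. Apply Theorem \ref{T:euler}(b).
\end{proof}

We fix $N$ so that $c_1(N-1)$ is much larger than $C_1$. We take $Y_0$ so large that $W>\mathsf c$ at $r=Y_0$.

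\begin{lemma}\label{L:spec}
The operator $\mathcal L$ generates a $C_0$-semigroup on $X$. For all but finitely many $\beta\in(0,\frac12)$, there is an invariant splitting $X=X_u\oplus X_s$ with $\dim X_u<\infty$, such that $e^{\sigma(\mathcal L+5\beta/7)}$ decays exponentially forward in time on $X_s$ and backward in time on $X_u$. We write $\mathcal L_u$ for the restriction of $\mathcal L+\frac57\beta$ to $X_u$.
\end{lemma}

\begin{proof}
All characteristics leave $B_{Y_0}$. So we may extend the datum, solve the symmetric hyperbolic system, and restrict; the result does not depend on the extension. The semigroup grows at most exponentially in $H^{N-2}(B_{Y_0})$. The boundary term in Lemma \ref{L:red} has a good sign, and hence
\[
\|e^{\sigma\mathcal L}\hat e\|_{H^{N-1}}\le Ce^{-\sigma}\|\hat e\|_{H^{N-1}}+C_\sigma\|\hat e\|_{H^{N-2}} .
\]
Since $H^{N-1}\subset H^{N-2}$ is compact, the essential growth bound is at most $-1$.

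By the spectral theorem for quasi-compact semigroups \cite[Theorem V.3.1]{EN}, the spectrum in $\{\operatorname{Re}\ge-\frac12\}$ consists of finitely many eigenvalues of finite multiplicity. On the complementary invariant subspace, the semigroup is $O(e^{-\sigma/2})$. It suffices to choose $\beta$ so that no eigenvalue has real part $-\frac57\beta$.
\end{proof}

\end{document}
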